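# Generic polynomials and the Beckmann–Black problem for all dihedral groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every dihedral group has a generic polynomial over every infinite field. This solves the Beckmann–Black problem for all dihedral groups. Over $\mathbb Q$, both statements were known for groups of order not divisible by $32$. The main step is that Noether's problem has a positive answer for all dihedral and semidihedral $2$-groups over all fields. We also determine the fields over which a generalized quaternion group has a generic polynomial, and solve the Beckmann–Black problem for these groups over number fields.

## 1. Introduction

Let $G$ be a finite group and $k$ an infinite field. We consider two problems of inverse Galois theory.

* **Generic polynomials.** Is there a polynomial over $k(t_1,\dots,t_s)$ with Galois group $G$ such that every $G$-extension of every field containing $k$ is the splitting field of a specialization?
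* **The Beckmann–Black problem.** Is every $G$-extension of $k$ a specialization of a regular $G$-extension of $k(t)$?

A positive answer to the first gives a positive answer to the second [Bl2]. Both answers are positive if Noether's field $k(G)=k(x_g:g\in G)^G$ is rational, that is, purely transcendental over $k$.

We write $D_{2n}$, $SD_{2n}$ and $Q_{2n}$ for the dihedral, semidihedral and generalized quaternion groups of order $2n$.

### Previous results

Saltman [Sa1] constructed generic extensions for $D_{2n}$ with $n$ odd. Black [Bl1, Bl2] studied Beckmann's question [Be] for dihedral groups and constructed generic extensions for $D_8$ and $D_{16}$. Together with Saltman's theorem on semidirect products, this covers $D_{2n}$ for $16\nmid n$. Ledet [Le1] treated $SD_{16}$. Chu, Hu and Kang [CHK] proved that $k(D_{16})$ and $k(SD_{16})$ are rational.

For larger $2$-groups of these types, the known results impose conditions on $k$, such as the presence of roots of unity or their traces [Bl2, Le2, HuK, KMZ]. For example, $k(G)$ is rational if $|G|=2n$ and $\zeta_{n/2}\in k$. To my knowledge, both problems were open over $\mathbb Q$ for $D_{2n}$ with $16\mid n$. One difficulty is that the cyclic subgroup of index $2$ has no generic polynomial over $\mathbb Q$ once $8\mid n$ [Sa1].

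For $Q_{16}$, Serre [GMS, Theorem 34.7] showed that Noether's problem has a negative answer over $\mathbb Q$. Hoshi, Kang and Yamasaki [HKY] extended this to some other fields. Kang [Ka] showed that $k(Q_{16})$ is rational if $k(\zeta_8)/k$ is cyclic.

For other groups, see [JLY], [KL] and the recent solution of Noether's problem for alternating groups [STZ].

### New results

**Theorem A.** *Let $k$ be an infinite field. Every dihedral group $G$ has a generic polynomial over $k$, and every $G$-extension of $k$ is a specialization of a regular $G$-extension of $k(t)$. The same holds for every group $A\rtimes S$, where $A$ is abelian of odd order and $S$ is a dihedral or semidihedral $2$-group.*

**Theorem B.** *Let $n=2^r\ge 8$, and let $G=D_{2n}$ or $SD_{2n}$. Then $k(G)$ is rational for every field $k$. The least number of parameters in a generic polynomial for $G$ over $\mathbb Q$ is $n/2$.*

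**Theorem C.** *Let $n=2^r\ge8$, let $\operatorname{char}k\neq2$, and put $E=k(\zeta_n+\zeta_n^{-1})$.*

1. *If $E=k$, or if $-1$ is a sum of two squares in $E$, then $k(Q_{2n})$ is rational.*
2. *Otherwise $k(Q_{2n})$ is not retract rational, and $Q_{2n}$ has no generic polynomial over $k$. This applies to $k=\mathbb Q$.*
3. *Over every number field, the Beckmann–Black problem has a positive answer for $Q_{2n}$, and for $A\rtimes Q_{2n}$ with $A$ abelian of odd order.*

### Method

We start from the idea of Kang, Michailov and Zhou [KMZ]. One induces a character of a large cyclic subgroup and discards the rest of the regular representation by the no-name lemma. Taking invariants of the cyclic subgroup then leaves a monomial action.

In [KMZ] the ground field contains enough roots of unity to reduce to monomial actions of dimension at most three. Without those roots we must keep all Galois conjugates of the character, so the dimension is unbounded. Two further steps deal with this.

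First, we enlarge the cyclic subgroup by an odd factor, which makes the monomial action explicit (§3). This step draws on the treatment of cyclic groups by Saltman [Sa1] and Lenstra [Len].

Second, we read the monomial variables as the successive ratios of two solutions of a second-order linear difference equation. The coefficients of that equation linearize the action (§4). The formulas for the coefficients are classical; compare the noncommutative Vieta theorem [GR].

## 2. Tools

Write $F^{(s)}=F(t_1,\dots,t_s)$. A group acting on $F$ is understood to fix the $t_i$. For a vector space $V$, let $F(V)$ be the fraction field of its symmetric algebra over $F$. For a lattice $M$, let $F(M)$ be the fraction field of its group algebra.

**(T1) No-name lemma** ([HK]; see [KMZ, Theorem 2.2]). Suppose a finite group $H$ acts on $F(x_1,\dots,x_s)$, preserves $F$ and $\sum Fx_i$, and is faithful on $F$. Then $F(x_1,\dots,x_s)\cong F^{(s)}$, equivariantly over $F$.

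**(T2)** Let $H$ act on $F$, and let $0\to M'\to M\to M''\to0$ be an exact sequence of $H$-lattices. Suppose that $M''$ is a permutation lattice of rank $s$ and that $H$ is faithful on $F(M')$. Then $F(M)\cong F(M')^{(s)}$ equivariantly. This follows by applying (T1) to monomials lifting a permuted basis of $M''$.

A *generic $G$-extension* is a $G$-torsor over a dense open subset of an affine space over $k$, such that every $G$-torsor over every field $F\supseteq k$ is its fibre at an $F$-point. The function field of a variety is *retract rational* if the identity map of some dense open subset factors through an open subset of an affine space.

**(T3)** ([Sa1], [Sa2], [JLY, Chapter 5]). For $k$ infinite, the following are equivalent:

* $G$ has a generic polynomial;
* $G$ has a generic extension;
* $k(G)$ is retract rational.

Retract rationality is preserved by stable isomorphism and by extension of the ground field.

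**(T4)** ([Sa2, Theorem 4.12], [Sa1, Theorem 3.5]). Over an infinite field, every abelian group $A$ of odd order has a generic extension. If a $2$-group $S$ has a generic extension, so does every semidirect product $A\rtimes S$.

In characteristic $2$, the field $k(G)$ is rational for every $2$-group $G$, by the theorem of Kuniyoshi and Gaschütz (see [JLY, Chapter 5]). In §§3, 4 and 6 we therefore assume $\operatorname{char}k\ne2$.

## 3. Enlarging the cyclic subgroup

Let $n=2^r\ge8$ and $m=n/4$. Let $G$ be $D_{2n}$, $SD_{2n}$ or $Q_{2n}$.

Put $a=5$ in characteristic $0$, and $a=5p^2$ in characteristic $p$. Then $a\equiv5\pmod 8$, and $N=a^m-1$ is invertible in $k$. We have $N=nu$, where
$$u=u_0u_1\cdots u_{r-2},\qquad u_0=\frac{a-1}4,\qquad u_j=\frac{a^{2^{j-1}}+1}{2}\quad(j\ge1).$$
The $u_j$ are odd. They are pairwise coprime, because $a$ has order $2^j$ modulo every prime factor of $u_j$.

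The subgroup $\Gamma=\langle -1,a\rangle$ of $(\mathbb Z/N)^\times$ has order at most $2m$ and maps onto $(\mathbb Z/n)^\times$. Hence it maps isomorphically onto $(\mathbb Z/n)^\times$.

Put $e=-1$ for $D_{2n}$ and $Q_{2n}$. Put $e=-a^{m/2}$ for $SD_{2n}$, so that $e\equiv-1+n/2\pmod n$. In every case
$$\Gamma=\langle a\rangle\times\langle e\rangle\cong C_m\times C_2 .$$

Let $\tilde G$ be the group of order $2N$ generated by $\rho,\tau$ with relations
$$\rho^N=1,\qquad \tau\rho\tau^{-1}=\rho^e,\qquad
\tau^2=\begin{cases}\rho^{N/2}&\text{if }G=Q_{2n},\\ 1&\text{otherwise.}\end{cases}$$
Then $\tilde G=U\rtimes G$, where $U=\langle\rho^n\rangle$ and $G=\langle\rho^u,\tau\rangle$.

Let $\zeta$ be a primitive $N$-th root of unity, $L=k(\zeta)$ and $\Pi=\operatorname{Gal}(L/k)$. For $\pi\in\Pi$ write $\pi(\zeta)=\zeta^{\kappa(\pi)}$. Let $\gamma(\pi)$ be the element of $\Gamma$ congruent to $\kappa(\pi)$ modulo $n$. Let $\Pi$ act on $\tilde G$ by
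$$\rho\mapsto\rho^{\kappa(\pi)/\gamma(\pi)},\qquad\tau\mapsto\tau .$$
This action fixes $G$ pointwise. Put
$$\mathcal G=\tilde G\rtimes\Pi=U\rtimes(G\times\Pi).$$

A *representation of $\mathcal G$* will mean a finite-dimensional $L$-vector space with a semilinear action, where $\mathcal G$ acts on $L$ through $\Pi$. If $\tilde G$ is faithful on such a space $\tilde V$, then $\mathcal G$ is faithful on $L(\tilde V)$.

We use the following induced representations. Let $d\mid N$, put $\zeta_d=\zeta^{N/d}$, and let $\Delta$ be a quotient of $\Gamma$ through which $\Gamma\to(\mathbb Z/d)^\times$ factors. If $G=Q_{2n}$, assume that $d$ is odd. The formulas
$$\rho x_b=\zeta_d^{\,b}x_b,\qquad \tau x_b=x_{eb},\qquad \pi x_b=x_{\gamma(\pi)b}\qquad(b\in\Delta)$$
respect the relations of $\mathcal G$. They define a representation $V(\Delta,d)$ with basis $(x_b)$.

**Proposition 3.1.** *Let $V$ be a faithful representation of $G$ over $k$. Let $\tilde V$ be a representation of $\mathcal G$ on which $\tilde G$ is faithful, and put $K=L(\tilde V)^{\mathcal G}$. Then*
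$$\bigl(k(V)^G\bigr)^{(2m+\dim\tilde V)}\cong K^{(2m+\dim V)}. \tag{1}$$
*In particular, $k(G)$ and $K$ are stably isomorphic. If $K$ is rational and $\dim V+\dim\tilde V\le 6m$, then $k(G)$ is rational.*

*Proof.* **Step 1: principal ideals.** For $0\le j\le r-2$, let $\omega_j\in\mathbb C$ be a primitive $2^j$-th root of unity and let $O_j=\mathbb Z[\omega_j]$. Sending $\omega_j$ to $a$ defines a surjective ring homomorphism $O_j\to\mathbb Z/u_j$.

Its kernel is principal. This is clear for $j=0$. For $j\ge1$, consider
$$\frac{a-\omega_j}{1-\omega_j}=1+\frac{a-1}{1-\omega_j}\in O_j .$$
This element lies in the kernel, since $1-a$ is a unit modulo $u_j$. It has norm $u_j$, so it generates the kernel.

**Step 2: lattices.** Let $\Delta_j=\langle-1,\omega_j\rangle$. It is a quotient of $\Gamma$ via $-1\mapsto-1$ and $a\mapsto\omega_j$. Its order is $d_j=\max(2,2^j)$, and $\sum_jd_j=2m$. Put
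$$P_j=\ker\bigl(\mathbb Z[\Delta_j]\to O_j\to\mathbb Z/u_j\bigr).$$

Let $\epsilon$ denote the group element $-1\in\Delta_j$. There is an exact sequence
$$0\to O_j\to\mathbb Z[\Delta_j]\to\mathbb Z[\Delta_j/\langle\epsilon\rangle]\to0, \tag{2}$$
where $O_j\cong\mathbb Z[\Delta_j]/(1+\epsilon)$ is identified with $(1-\epsilon)\mathbb Z[\Delta_j]$.

On this submodule, the map to $\mathbb Z/u_j$ is twice the map of Step 1. Since $u_j$ is odd, it is surjective, and its kernel is isomorphic to $O_j$. Hence there is also an exact sequence
$$0\to O_j\to P_j\to\mathbb Z[\Delta_j/\langle\epsilon\rangle]\to0. \tag{3}$$

Let $G\times\Pi$ act on these lattices through the homomorphism to $\Gamma$ given by $\rho^u\mapsto1$, $\tau\mapsto e$, $\pi\mapsto\gamma(\pi)$. Let $F$ be any field with a faithful action of $G\times\Pi$. Applying (T2) to (3) and (2), and then (T1), gives equivariant isomorphisms
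$$F(P_j)\cong F(O_j)^{(d_j/2)}\cong F(\mathbb Z[\Delta_j])\cong F^{(d_j)}. \tag{4}$$

**Step 3: comparison.** Put $W=\bigoplus_jV(\Delta_j,u_j)$. It has dimension $2m$, the group $U$ is faithful on it, and $\rho^u$ acts trivially. Let $\mathcal G$ act on $F=L(V)$ through $G\times\Pi$.

Since the $u_j$ are pairwise coprime, $F(W)^U=F(\bigoplus_jP_j)$. Repeated use of (4) identifies this field with $F^{(2m)}$. Therefore
$$F(W)^{\mathcal G}\cong\bigl(k(V)^G\bigr)^{(2m)} .$$
The group $\mathcal G$ is faithful on both $F(W)$ and $L(\tilde V)$. By (T1), both sides of (1) are isomorphic to $F(W\oplus\tilde V)^{\mathcal G}$.

For the remaining assertions, replace $V$ by an irreducible constituent on which the central involution acts nontrivially. This constituent is faithful and embeds in the regular representation. By (T1),
$$k(G)\cong\bigl(k(V)^G\bigr)^{(8m-\dim V)}.$$
The assertions now follow from (1). ∎

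## 4. Dihedral and semidihedral 2-groups

Let $J=\mathbb Z[\Gamma]/\mathbb Z\sum_{b\in\Gamma}b$. The field $k(J)$ is generated by elements $\xi_b$, for $b\in\Gamma$, subject only to $\prod_b\xi_b=1$. The group $\Gamma$ permutes the $\xi_b$ regularly, and it is faithful on $k(J)$.

**Lemma 4.1.** *There is an isomorphism*
$$\bigl(k(J)^{(1)}\bigr)^{\langle e\rangle}\cong k(f_i,q_i:i\in\mathbb Z/m)$$
*onto a rational function field in $2m$ variables, under which $a$ acts by $f_i\mapsto f_{i+1}$ and $q_i\mapsto q_{i+1}$.*

*Proof.* Put $v_i=\xi_{a^i}$ and $w_i=\xi_{ea^i}$. Then $a$ shifts the indices, and $e$ exchanges $v_i$ with $w_i$. Define
$$f_i=\frac{v_iv_{i+1}-w_iw_{i+1}}{v_i-w_i},\qquad
h_i=v_iw_i\,\frac{v_{i+1}-w_{i+1}}{v_i-w_i}.$$
These elements are fixed by $e$ and shifted by $a$. They satisfy $\prod_ih_i=1$ and
$$v_iv_{i+1}=f_iv_i-h_i,\qquad w_iw_{i+1}=f_iw_i-h_i. \tag{5}$$

Let $F=k(f_i,h_i:i\in\mathbb Z/m)$, and put
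$$M_i=\begin{pmatrix}0&1\\-h_i&f_i\end{pmatrix}.$$
Equations (5) say that
$$M_i\binom1{v_i}=v_i\binom1{v_{i+1}},\qquad M_i\binom1{w_i}=w_i\binom1{w_{i+1}} .$$
Thus the matrix $M_{m-1}\cdots M_0$, which has entries in $F$, has eigenvectors $(1,v_0)^{\mathsf T}$ and $(1,w_0)^{\mathsf T}$. The eigenvalues are $\lambda=\prod v_i$ and $\lambda^{-1}=\prod w_i$, and they are distinct.

It follows that $[F(\lambda):F]\le2$ and $v_0,w_0\in F(\lambda)$. By (5), all $v_i$ and $w_i$ lie in $F(\lambda)$. So $[k(J):F]\le2$, and therefore $F=k(J)^{\langle e\rangle}$.

The field $F$ has transcendence degree $2m-1$. Its generators $f_0,\dots,f_{m-1},h_0,\dots,h_{m-2}$ are therefore algebraically independent. The assignments
$$f_i\mapsto f_i,\qquad h_i\mapsto q_{i+1}/q_i,\qquad t\mapsto q_0+\dots+q_{m-1}$$
give the required equivariant isomorphism $F(t)\to k(f_i,q_i)$. ∎

**Proof of Theorem B.** Take $\tilde V=V(\Gamma,N)$, and identify the group of Laurent monomials in the $x_b$ with $\mathbb Z[\Gamma]$. Then
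$$L(\tilde V)^{\langle\rho\rangle}=L(I),\qquad I=\ker(\mathbb Z[\Gamma]\to\mathbb Z/N).$$
The lattice $I$ has index $N$. It contains the monomials
$$s_b=x_bx_{-b},\qquad \xi_b=\frac{x_{ab}}{x_b}\Bigl(\frac{x_{-b}}{x_b}\Bigr)^{(a-1)/2},$$
which satisfy
$$\prod_b\xi_b=1,\qquad s_{-b}=s_b,\qquad \xi_b\xi_{-b}=s_{ab}/s_b. \tag{6}$$

Let $I'\subseteq I$ be the subgroup generated by $s_1$ and the $\xi_b$. By (6) it contains every $s_b$. In $\mathbb Z[\Gamma]/I'$ we therefore have $x_{-b}=x_b^{-1}$ and $x_{ab}=x_b^a$. This quotient is cyclic of order dividing $a^m-1=N$, so $I'=I$.

We obtain a surjection of abelian groups $J\oplus\mathbb Z\to I$. Both sides are free of rank $2m$, so it is bijective. By (6), it gives an exact sequence of $\Gamma$-lattices
$$0\to J\to I\to\mathbb Z\to0$$
with trivial action on $\mathbb Z$. By (T2), $k(I)\cong k(J)^{(1)}$ as fields with $\Gamma$-action.

On $L(I)=L\otimes_kk(I)$, the element $\tau$ acts as $1\otimes e$, and $\pi$ acts as $\pi\otimes\gamma(\pi)$. Lemma 4.1 now gives
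$$L(\tilde V)^{\tilde G}=L(f_i,q_i:i\in\mathbb Z/m),$$
where $\Pi$ permutes the variables. By (T1), $K=L(\tilde V)^{\mathcal G}$ is rational over $k$, of transcendence degree $2m$.

By Galois descent, $V=\tilde V^\Pi$ is a faithful $k$-representation of $G$ of dimension $2m$. Proposition 3.1 shows that $k(G)$ is rational.

It remains to count parameters for $k=\mathbb Q$. The field $L(\tilde V)^{U\rtimes\Pi}$ is a $G$-stable subfield of $k(V)$. The group $G$ is faithful on it, and its fixed field is the rational field $K$. Such a subfield yields a generic polynomial with $\operatorname{trdeg}_kK=n/2$ parameters ([KeM]; see also [JLY, Chapter 1]).

Conversely, the number of parameters is at least the essential dimension of $G$ [JLY, Chapter 8]. For a $2$-group over $\mathbb Q$, this is the least dimension of a faithful rational representation [KaM, Theorem 4.1]. Since $G$ contains an element of order $n$, that dimension is at least $\varphi(n)=n/2$. ∎

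## 5. Proof of Theorem A

Say that $G$ has *property* (L) over $k$ if the following holds. Given distinct $c_1,\dots,c_s\in k$ and $s$ torsors under $G$ over $k$, there is a $G$-torsor over an open neighbourhood of the $c_i$ in $\mathbb A^1_k$ having these torsors as its fibres at the $c_i$.

A generic extension gives (L), by Lagrange interpolation in its base.

Property (L) gives a positive answer to the Beckmann–Black problem. Indeed, prescribe the given field extension as one fibre and the trivial torsor as another. The first fibre makes the covering curve connected. The second gives this smooth curve a rational point, so it is geometrically connected.

**Proof of Theorem A.** Every dihedral group has the form $A\rtimes S$, where $A$ is cyclic of odd order and $S$ is $C_2$, $C_2\times C_2$ or a nonabelian dihedral $2$-group. The field $k(S)$ is rational: this is known for $|S|\le8$ (see [CHK, Proposition 2.6] for $D_8$), and it is Theorem B in the remaining dihedral and semidihedral cases.

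By (T3) and (T4), $A\rtimes S$ has a generic extension and a generic polynomial. Hence it also has property (L). ∎

For Theorem C we need a version of Saltman's semidirect product argument that assumes only (L).

**Lemma 5.1.** *Let $k$ be infinite, $S$ a $2$-group and $A$ an abelian group of odd order. If $S$ has property* (L)*, so does $A\rtimes S$.*

*Proof.* Let $R$ be the semilocal ring of $\mathbb A^1$ at $c_1,\dots,c_s$, and let $\bar R=k^s$ be the product of its residue fields. We must lift a given $(A\rtimes S)$-torsor from $\bar R$ to $R$.

Lift the induced $S$-torsor to an $S$-Galois algebra $R'/R$. Put $\bar R'=R'\otimes_R\bar R$, and let $A'$ be the twist of $A$ by $R'$. By twisting, it suffices to show that $H^1(R,A')\to H^1(\bar R,A')$ is surjective.

The corestriction $H^1(\bar R',A)\to H^1(\bar R,A')$ is surjective, because $|S|$ is invertible on $A$. The map $H^1(R',A)\to H^1(\bar R',A)$ is also surjective. Indeed, $R'$ is semilocal and $\bar R'$ is the product of its residue fields, so any $\bar R'$-point of the base of a generic $A$-extension lifts to $R'$. Since corestriction commutes with base change, the lemma follows. ∎

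## 6. Generalized quaternion groups

Let $G=Q_{2n}$. Let $\mathbb H=(-1,-1)_k$ be the quaternion algebra with standard generators $\mathbf i,\mathbf j$.

The extension $E=k(\zeta_n+\zeta_n^{-1})$ of $k$ is cyclic of degree dividing $m$. Let $\sigma$ generate its Galois group, and let it act on $\mathbb H_E=\mathbb H\otimes_kE$ through $E$. Define the $k$-variety
$$Y=\{(g,z)\in\mathbb H_E^\times\times E^\times:\ \operatorname{Nrd}(g)=\sigma(z)/z\}.$$
Here and below, groups over $E$ are regarded over $k$ by Weil restriction. Over $\bar k$, the variety $Y$ is a product of copies of $SL_2$ and $\mathbb G_m$. In particular it is smooth and geometrically integral.

**Proposition 6.1.** *There is a representation $\tilde V$ of $\mathcal G$ of dimension $4m$, faithful on $\tilde G$, such that $L(\tilde V)^{\mathcal G}\cong k(Y)^{(d)}$ for some $d\ge0$.*

*Proof.* **Step 1: the representation.** Let $\tilde V$ have as basis the entries of the matrices
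$$X_i=\begin{pmatrix}x_i&y_i\\x_i'&y_i'\end{pmatrix}\qquad(i\in\mathbb Z/m).$$
Put $D=\operatorname{diag}(\zeta,\zeta^{-1})$ and $w=\begin{pmatrix}0&-1\\1&0\end{pmatrix}$. Writing $\gamma(\pi)=(-1)^\varepsilon a^l$, define
$$\rho(X_i)=X_iD^{a^i},\qquad \tau(X_i)=X_iw,\qquad \pi(X_i)=w^{-\varepsilon}X_{i+l}w^{\varepsilon}.$$
The relations of $\mathcal G$ follow from $wDw^{-1}=D^{-1}$ and $w^2=-1=D^{N/2}$. The group $\tilde G$ acts faithfully.

**Step 2: invariants of $\tilde G$.** In analogy with Lang's map, put
$$\theta_i=\Bigl(\frac{x_ix_i'}{y_iy_i'}\Bigr)^{(a-1)/4},\qquad T_i=\operatorname{diag}(\theta_i,\theta_i^{-1}),$$
$$g_i=X_{i+1}T_i^{-1}X_i^{-1},\qquad z_i=\det X_i .$$
Then
$$\rho(T_i)=T_iD^{a^i(a-1)},\qquad\tau(T_i)=w^{-1}T_iw,\qquad\pi(T_i)=w^{-\varepsilon}T_{i+l}w^\varepsilon .$$
Hence $g_i$ and $z_i$ are $\tilde G$-invariant, and
$$\det g_i=z_{i+1}/z_i,\qquad\pi(g_i)=w^{-\varepsilon}g_{i+l}w^\varepsilon,\qquad\pi(z_i)=z_{i+l}. \tag{7}$$

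Let $F$ be generated over $L$ by the $z_i$ and the entries of the $g_i$. Put $\lambda=\prod\theta_i$ and $F'=F(\lambda)$. We have
$$g_{m-1}\cdots g_0=X_0\operatorname{diag}(\lambda^{-1},\lambda)X_0^{-1}.$$
So $[F':F]\le2$, and $F'$ contains the slopes $x_0'/x_0$ and $y_0'/y_0$ of the two eigenlines.

Induction using $g_iX_i=X_{i+1}T_i^{-1}$ shows that $F'$ contains
$$x_i'/x_i,\qquad y_i'/y_i,\qquad x_{i+1}/(\theta_ix_i)$$
for every $i$. It also contains $x_iy_i$, because $z_i=x_iy_i(y_i'/y_i-x_i'/x_i)$.

It follows that $\theta_i\in x_i^{a-1}F'^\times$, and hence $x_{i+1}\in x_i^aF'^\times$. Thus $L(\tilde V)=F'(x_0)$ and $x_0^N\in F'$. We conclude that $[L(\tilde V):F]\le2N=|\tilde G|$, so $F=L(\tilde V)^{\tilde G}$.

**Step 3: descent.** The equations $\det g_i=z_{i+1}/z_i$ define an irreducible subvariety of $GL_2^m\times\mathbb G_m^m$ of dimension $4m$. By transcendence degree, $F$ is its function field. We identify the $k$-form defined by (7).

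The tuples $(z_i)\in L^m$ with $\pi(z_i)=z_{i+l}$ for all $\pi$ form a cyclic Galois $k$-algebra $\mathcal E$, whose group is generated by the shift. The kernel of $\pi\mapsto l$ has fixed field $E$, so $\mathcal E\cong E^s$ with $s=m/[E:k]$.

The corresponding $k$-form of $M_2(L)^m$ contains $\mathcal E$ and the constant tuples $\operatorname{diag}(\sqrt{-1},-\sqrt{-1})$ and $w$. It is therefore $\mathbb H\otimes\mathcal E$. Hence $F^\Pi$ is the function field of the variety $\mathcal Y$ defined like $Y$, with $\mathcal E$ in place of $E$.

Let
$$H_s=\Bigl\{(g_1,\dots,g_s)\in(\mathbb H_E^\times)^s:\ \prod_j\operatorname{Nm}_{E/k}\operatorname{Nrd}(g_j)=1\Bigr\}.$$
Forgetting $z$ makes $\mathcal Y$ a $\mathbb G_m$-torsor over $H_s$, and makes $Y$ a $\mathbb G_m$-torsor over $H_1$. Both torsors are generically trivial by Hilbert 90. Replacing $g_1$ by $g_1\cdots g_s$ gives an isomorphism of varieties $H_s\cong H_1\times(\mathbb H_E^\times)^{s-1}$. So $\mathcal Y$ is birational to the product of $Y$ with an affine space. ∎

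By Propositions 3.1 and 6.1, $k(G)$ is stably isomorphic to $k(Y)$.

### Proof of Theorem C(1)

If $E=k$, then $Y=SL_1(\mathbb H)\times\mathbb G_m$. This is rational, since $SL_1(\mathbb H)$ is a smooth quadric with a rational point.

If $-1$ is a sum of two squares in $E$, then $\mathbb H_E\cong M_2(E)$. The map
$$(g,z)\mapsto\bigl(g\cdot\operatorname{diag}(z/\sigma(z),1),\,z\bigr)$$
identifies $Y$ with the rational variety $R_{E/k}(SL_2\times\mathbb G_m)$.

By Proposition 3.1, it remains to find a faithful $k$-representation of $G$ of dimension at most $2m$. The elements
$$\frac{\zeta_n+\zeta_n^{-1}}2+\frac{\zeta_n^{1-m}+\zeta_n^{m-1}}2\,\mathbf i\qquad\text{and}\qquad\mathbf j$$
generate a copy of $G$ in $\mathbb H_E^\times$. In the first case take $V=\mathbb H$, of dimension $4\le2m$. In the second take $V=E^2$. ∎

### Proof of Theorem C(2)

Here $E\ne k$ and $\mathbb H_E$ is a division algebra, so $\operatorname{char}k=0$. By (T3), we may enlarge $k$ inside $E$ and assume that $E=k(\sqrt c)$ is quadratic over $k$. The norm form $\nu=\langle1,1,1,1\rangle$ of $\mathbb H$ is anisotropic over $E$.

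Following Serre's strategy [GMS, §33], we construct a nonconstant unramified cohomology class. Put
$$f=z\,\sigma(z),\qquad\alpha=(f)\cup(-1)\cup(-1)\in H^3_{\text{ét}}(Y,\mathbb Z/2).$$

**The class is unramified.** Let $v$ be a discrete valuation of $k(Y)$ that is trivial on $k$. The residue of $\alpha$ at $v$ is $v(f)\cdot(-1)\cup(-1)$, so we may assume that $v(f)$ is odd.

Since $f$ has the form $x^2-cy^2$, the element $c$ is then a square in the residue field, and hence in the completion. Thus $f=z^2\operatorname{Nrd}(g)$ is a sum of four squares in the completion. As $v(f)$ is odd, $\nu$ is isotropic over the residue field. So $(-1)\cup(-1)$ vanishes there, and the residue is zero.

Now suppose that $k(Y)$ is retract rational. Then every unramified class comes from $k$ [Me, Proposition 2.15]. Since $Y$ is smooth, specialization shows that $\alpha$ takes this constant value at every field-valued point. Its value at $(1,1)$ is zero. Hence $\alpha$ vanishes at every point of $Y$ over every extension of $k$.

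**A point where the class is nonzero.** Put
$$F_0=k(t_1,t_2,t_3),\qquad h=c+t_1^2+t_2^2+t_3^2 .$$
We use Cassels' theorem [Lam, IX.2.1]: if the sum of $s\ge2$ squares is anisotropic over a field $F$, and $b+t^2$ is a sum of $s$ squares in $F(t)$ for some $b\in F^\times$, then $b$ is a sum of $s-1$ squares in $F$.

Since $c$ is not a square in $k$, three applications show that $h$ is not a sum of four squares in $F_0$. So the Pfister form $\psi=\nu\perp-h\nu$ is anisotropic over $F_0$.

Let $\phi=\langle1,-c\rangle\perp-h\nu$, and let $F_1$ be the function field over $F_0$ of the affine quadric $\phi=0$. Over $F_1$ we have
$$x^2-cy^2=h\operatorname{Nrd}(q)\ne0$$
with $x,y\in F_1$ and $q\in\mathbb H\otimes F_1$. Put
$$z=x+y\sqrt c,\qquad g=z^{-1}\bigl(\sqrt c+t_1\mathbf i+t_2\mathbf j+t_3\mathbf{ij}\bigr)\,q .$$
Then $\operatorname{Nrd}(g)=z^{-2}h\operatorname{Nrd}(q)=\sigma(z)/z$, so $(g,z)\in Y(F_1)$. The value of $\alpha$ at this point is $(h)\cup(-1)\cup(-1)$.

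If this symbol vanishes, then $h$ is a reduced norm from $\mathbb H\otimes F_1$ [MS, Theorem 12.2]. Hence $\psi$ becomes hyperbolic over the function field of $\phi$. Since $\psi$ is anisotropic and both forms represent $1$, the subform theorem [Lam, X.4.5] shows that $\phi$ is a subform of $\psi$ over $F_0$.

By Witt cancellation, $\langle1,-c\rangle$ is then a subform of $\nu$ over $F_0$. So $\nu$ is isotropic over $E(t_1,t_2,t_3)$, and hence over $E$. This is a contradiction.

Therefore neither $k(Y)$ nor $k(G)$ is retract rational, and (T3) completes the proof. ∎

### Proof of Theorem C(3)

Let $k$ be a number field. By Lemma 5.1, it suffices to prove property (L) for $G$.

Since $k(G)$ and $k(Y)$ are stably isomorphic, the quotient of some faithful linear representation of $G$ is birational to $Y\times\mathbb A^d$ for some $d$. So a dense open subset $Z\subseteq Y\times\mathbb A^d$ carries a versal $G$-torsor. In particular, every $G$-torsor over $k$ is its fibre at a point of $Z(k)$ [GMS, §5].

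Consider the connected, $k$-rational algebraic group
$$B=\mathbb G_m\times\mathbb H_E^\times\times SL_1(\mathbb H_E)$$
and the morphism
$$B\to Y,\qquad(b,q,g')\mapsto\bigl(\sigma(q)\,g'q^{-1},\ b\operatorname{Nrd}(q)\bigr).$$

We claim that it is surjective on $k$-points. Let $(g,z)\in Y(k)$. Then $\sigma(z)/z=\operatorname{Nrd}(g)$ is totally positive. So $z$ has the same sign at all real places of $E$ above a given real place of $k$. By weak approximation, $z/b$ is totally positive for some $b\in k^\times$. By the Hasse–Minkowski theorem, $z/b=\operatorname{Nrd}(q)$ for some $q\in\mathbb H_E^\times$. The element $g'=\sigma(q)^{-1}gq$ has reduced norm $1$, which proves the claim.

Given finitely many $G$-torsors over $k$, choose corresponding points of $Z(k)$ and lift them to the group $B\times\mathbb G_a^d$. This group has a dense open subset isomorphic to an open subset of an affine space. Since its $k$-points are dense, some translate of that subset contains all the lifted points.

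Lagrange interpolation now gives a rational map from $\mathbb A^1$ to the group that takes the prescribed values at the $c_i$. Composing with the map to $Y\times\mathbb A^d$ and pulling back the torsor on $Z$ proves (L). ∎

**Remark.** Theorem A shows that $\mathbb Q(D_{2n})$ is retract rational for every $n$. We do not decide whether it is rational for every $n$, for example for $n=47$.
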